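\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Bulk Universality to All Orders for $\beta$-Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $\beta$-ensembles with arbitrary $\beta>0$ and a smooth potential whose limiting spectrum is one interval. We prove that the local eigenvalue statistics at a fixed point of the bulk have a complete asymptotic expansion in the powers $n^{-j-2k^2/\beta}$. The terms with $k\ne0$ oscillate, with explicit phases. Every term is obtained from one of a sequence of nonzero functionals, depending only on $\beta$, by a differential operator. In particular, the rate of convergence to the $\mathrm{Sine}_\beta$ process is $n^{-\min(1,2/\beta)}$, and this exponent cannot be improved.
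\end{abstract}

\section{Introduction and main results}

The subject of this paper is the law of $n$ real points with density
\begin{equation}\label{model}
Q_{n,\beta}^{-1}\prod_{i=1}^ne^{-n\beta V(\lambda_i)/2}\prod_{i<j}|\lambda_i-\lambda_j|^\beta,\qquad\beta>0 .
\end{equation}
For $\beta=1,2,4$ these are the eigenvalues of an orthogonal, unitary or symplectic invariant ensemble. Their normalized counting measure converges to the equilibrium measure $\mu(d\lambda)=\rho(\lambda)d\lambda$ of $V$ (see \cite{Jo}). The local regime at a point $\lambda_0$ with $\rho(\lambda_0)>0$ concerns the rescaled points
\begin{equation}\label{xi}
\xi_i=n\rho(\lambda_0)(\lambda_i-\lambda_0).
\end{equation}
According to the universality conjecture, their correlation functions and gap probabilities have limits which do not depend on $V$.

For $\beta=2$ this was proved in \cite{PS,DKMVZ}, and for $\beta=1,4$ and polynomial potentials in \cite{DG}. Shcherbina treated orthogonal ensembles with even analytic potentials and one interval spectrum, in the bulk \cite{S1} and at the edge \cite{S2}. For general $\beta$ the limit of the Gaussian ensemble is the $\mathrm{Sine}_\beta$ process \cite{VV}. Its universality was established in \cite{BEY1,S3,BFG,LSY}, and a recent approach through loop equations is given in \cite{BH}.

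These theorems identify the limit. Their quantitative versions compare (\ref{model}) with a Gaussian ensemble of the same size, and do not determine the distance to the limit. Corrections in the bulk have been found in integrable cases. For $\beta=2$ they follow from the asymptotics of orthogonal polynomials \cite{DKMVZ,EM}. For the Gaussian and Laguerre ensembles, the first corrections to the density were computed for $\beta=1,4$ in \cite{FFG} and for even $\beta$ in \cite{DF}. The latter paper is the closest to ours. It exhibits oscillating terms of the orders $n^{-2k^2/\beta}$, as suggested by Haldane's heuristic theory of one dimensional fluids \cite{Ha}. For circular ensembles, where rotation invariance removes these terms, see \cite{FS}. At the edge, expansions are proved for unitary ensembles in \cite{Bo,LMZ}. Bornemann \cite{Bo} found there that the corrections result from applying differential operators to the limit law.

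We obtain the whole expansion in the bulk, for all $\beta>0$. Put $\kappa=2/\beta$. Let $\rho_0(\lambda)=\sqrt{4-\lambda^2}/2\pi$, and let $\omega$ be the arcsine law on $[-2,2]$. Square brackets denote divided differences, so that $f[\lambda,x]=(f(\lambda)-f(x))/(\lambda-x)$. Set
\[
Tf(\lambda)=2\int f[\lambda,x]\,\omega(dx).
\]
Our conditions are those of \cite{S2}, without evenness and with smoothness in place of analyticity.

\begin{description}
\item[C1.] \textit{$V$ is continuous, $V(\lambda)\ge(2+\epsilon)\log|\lambda|$ for large $|\lambda|$ and some $\epsilon>0$, and the support of $\mu$ is $[-2,2]$.}
\item[C2.] \textit{$V$ is infinitely differentiable near $[-2,2]$.}
\item[C3.] \textit{$\rho=P\rho_0$, where $P=\frac12TV'$ is positive on $[-2,2]$.}
\item[C4.] \textit{The function $2\int\log|\lambda-x|\mu(dx)-V(\lambda)$ attains its maximum only on $[-2,2]$.}
\end{description}

The size and the phase of the oscillations are given by
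\begin{equation}\label{Lam}
\Lambda=n\rho(\lambda_0)(4-\lambda_0^2),\qquad y=n\int_{-2}^{\lambda_0}\rho(x)dx+\theta,
\end{equation}
\begin{equation}\label{theta}
\theta=\frac{\kappa-1}2\Big(\rho_0(\lambda_0)\,(T\log P)(\lambda_0)-\frac1\pi\arcsin\frac{\lambda_0}2\Big).
\end{equation}

Next we describe the observables. For a function $\Phi$ of a finite configuration $\xi=\{\xi_1<\dots<\xi_p\}$, $p\ge0$, put
\[
\tau_s\Phi(\xi)=\Phi(\xi+s),\qquad \ell_j=\sum_i\xi_i^j\partial_i,\quad\partial_i=\frac\partial{\partial\xi_i},\quad j\ge0 .
\]
Let $\cU$ be the algebra with unit generated by the $\ell_j$. For $d\ge0$, let $\cO_d$ consist of the $\Phi$ with the following properties. For each $D\in\cU$ the function $D\Phi$ is of class $C^1$, and $D\Phi(\xi\cup\{x\})\to D\Phi(\xi)$ as $|x|\to\infty$. Moreover, all the norms
\[
\|\Phi\|_m=\max_D\sup_\xi\,(1+p)^{-d}\Big(|D\Phi(\xi)|+\max_i(1+|\xi_i|)^m|\partial_iD\Phi(\xi)|\Big)
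\]
are finite, where $D$ runs over the words of length at most $m$ in $\ell_0,\dots,\ell_m$. We call $\Phi$ \emph{local} if it depends only on the points in some bounded interval. An example is $\sum_{i_1<\dots<i_l}g(\xi_{i_1},\dots,\xi_{i_l})$ with $g\in C_c^\infty(\mathbb R^l)$.

\begin{theorem}\label{t:1}
Let $\beta>0$. There are linear functionals $\cS_k$, $k\in\mathbb Z$, continuous on each $\cO_d$ and depending only on $\beta$, with the following properties.
\begin{itemize}
\item[(i)] $\cS_k(\tau_s\Phi)=e^{-2\pi iks}\cS_k(\Phi)$. On local observables, $\cS_0$ is the expectation for the $\mathrm{Sine}_\beta$ process of unit intensity.
\item[(ii)] If $V$ satisfies \textbf{C1--C4}, then there are $D_0=1$ and $D_1,D_2,\ldots\in\cU$, with coefficients smooth in $\lambda_0\in(-2,2)$, such that for every $M$ and $d$, and some $m$,
\begin{equation}\label{main}
\E\{\Phi(\xi)\}=\sum_{\substack{k\in\mathbb Z,\ j\ge0\\ \kappa k^2+j<M}}\frac{e^{2\pi iky}}{\Lambda^{\kappa k^2}n^{j}}\,\cS_k(D_j\Phi)+O(n^{-M}\|\Phi\|_m).
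\end{equation}
The bound is uniform in $\Phi\in\cO_d$ and in $\lambda_0$ from compact subsets of $(-2,2)$.
\end{itemize}
\end{theorem}

The expansion also holds pointwise. For $x_1<\dots<x_l$, let $F_n(x)$ be either the $l$-point correlation function of the points (\ref{xi}) or, with $l=2$, the probability that $[x_1,x_2]$ contains a given number of them. Put $\ell_j^*F=-\sum_i\partial_{x_i}(x_i^jF)$ in the first case and $\ell_j^*F=-\sum_ix_i^j\partial_{x_i}F$ in the second, and let $(DD')^*=D'^*D^*$.

\begin{theorem}\label{t:2}
There are smooth functions $F^{(k)}$, independent of $V$ and $\lambda_0$, such that under conditions \textbf{C1--C4}
\[
F_n(x)=\sum_{\kappa k^2+j<M}\frac{e^{2\pi iky}}{\Lambda^{\kappa k^2}n^{j}}\,D_j^*F^{(k)}(x)+O(n^{-M})
\]
for every $M$. This holds uniformly, with all derivatives in $x$, on compact subsets of $\{x_1<\dots<x_l\}$ and of $\{|\lambda_0|<2\}$. The function $F^{(0)}$ is the corresponding quantity for $\mathrm{Sine}_\beta$.
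\end{theorem}

In particular, the first marginal density of (\ref{model}) equals
\begin{equation}\label{dens}
\rho(\lambda_0)\sum_{\kappa k^2+j<M}a_{k,j}(\lambda_0)\frac{e^{2\pi iky}}{\Lambda^{\kappa k^2}n^{j}}+O(n^{-M}),
\end{equation}
where the $a_{k,j}$ are smooth, $a_{0,0}=1$, and the $a_{k,0}$ are constants depending only on $\beta$. We do not evaluate these constants for general $\beta$. We do prove that every harmonic is present in (\ref{main}).

\begin{theorem}\label{t:3}
For every $\beta>0$ and every $k$ there is a local $\Phi\in\cO_1$ with $\cS_k(\Phi)\ne0$.
\end{theorem}

\begin{remark}
By Theorems \ref{t:1} and \ref{t:2} the error in bulk universality is $O(n^{-\min(1,2/\beta)})$. This is sharp. If $\beta>2$, take a real local $\Phi$ with $\cS_1(\Phi)\ne0$. Then for every $V$ and $\lambda_0$, the larger of the errors for $\Phi$ and $\tau_{1/4}\Phi$ has the exact order $n^{-2/\beta}$. If $\beta\le2$, then (\ref{dens}) shows that the one-point function contains the term $x\rho'(\lambda_0)/n\rho^2(\lambda_0)$, while its other terms of order $1/n$ are periodic in $x$. So the error has the exact order $1/n$ whenever $\rho'(\lambda_0)\ne0$.
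\end{remark}

The main step is to compare Gaussian ensembles of sizes $n$ and $n-1$. We push one eigenvalue to infinity by a rank one perturbation. The resulting evolution closes on the operators $\ell_j$, and to leading order it is a heat equation for the position of the local configuration. The eigenvalue can be pushed to either side, and comparing the two results quantizes the frequency $k$. Differential equations in the strength of a rank one perturbation were used at the edge by Bloemendal and Vir\'ag \cite{BV}. The passage to general $V$ rests on loop equations \cite{Jo,BG} and on the transport idea of \cite{S3,BFG}.

Besides the tridiagonal model \cite{DE}, the convergence of the Gaussian ensemble to $\mathrm{Sine}_\beta$ \cite{VV}, and the central limit theorem for its smooth linear statistics \cite{Jo}, we use two known bounds. Put $\nu=\sum_i\delta_{\lambda_i}-n\mu$. Under \textbf{C1--C4}, for every $\delta>0$ there is $c>0$ such that for large $n$
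\begin{equation}\label{conf}
\mathbf P\{\max|\lambda_i|>2+\delta\}\le e^{-cn},
\end{equation}
\begin{equation}\label{rig}
\mathbf P\{\sup_x|\nu((-\infty,x])|>n^\delta\}\le e^{-n^c}.
\end{equation}
The first is \cite[Proposition 2.1]{BG}. The second follows from the rigidity theorem \cite[Theorem 2.4]{BEY2}, valid for all $\beta>0$, when $V\in C^4(\mathbb R)$ and $V''$ is bounded below. By (\ref{conf}) the behavior of $V$ away from $[-2,2]$ is irrelevant for it.

\section{Proof of Theorem \ref{t:1}}

We fix $d$ and keep $\lambda_0$ in a compact subset of $(-2,2)$. The letters $C,c,m$ denote $n$-independent constants, which may change from line to line.

A \emph{series} is a formal sum $G=\sum_{j\ge0}n^{-j}G_j$, where each $G_j$ is a smooth function of the parameters with values in a finite dimensional subspace of $\cU$. Inside a series, $O(n^{-j})$ stands for the terms of order $j$ and higher. A series applied to an observable is always truncated at a sufficiently high order. For laws $\pi,\pi'$ of configurations with $O(n)$ points, we write $\pi\simeq\pi'G$ if for every $M$ and every sufficiently high truncation
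\[
|\pi(\Phi)-\pi'(G\Phi)|\le Cn^{-M}\|\Phi\|_m .
\]
Since $M$ is arbitrary, the loss of a fixed power of $n$ is harmless. Such relations can be composed, and they can be inverted if $G_0=1$.

Composition with a formal map $\xi\mapsto\xi+\sum_{j\ge1}n^{-j}p_j(\xi)$, with polynomial $p_j$, is a series, because the map is the exponential of a formal vector field. By Taylor's formula, an affine change of coordinates with such an expansion gives a relation $\simeq$.

Since $[\ell_0,\ell_j]=j\ell_{j-1}$, commutation with $\ell_0$ or $\ell_0^2$ lowers the sum of the indices of a word. Thus both operations are nilpotent on each element of $\cU$. Conjugation by $e^{v\ell_0^2+s\ell_0}$ therefore preserves $\cU$ and acts on each element polynomially in $v$ and $s$. In particular, $\|\tau_s\Phi\|_m\le C(1+|s|)^c\|\Phi\|_m$.

A Schwartz function $h(t)=\int\check h(s)e^{-2\pi ist}ds$ acts on observables as the multiplier $\int\check h(s)\tau_s\,ds$. We say that $\Phi$ has \emph{spectrum} in a closed set if it is annihilated by all $h$ vanishing near that set. Elements of $\cU$ do not enlarge the spectrum. Let $\Pi_K$ be a smooth multiplier which equals $1$ for $|t|\le K+\frac14$ and $0$ for $|t|\ge K+\frac12$, with derivatives bounded uniformly in $K$.

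The operator $e^{v\ell_0^2}$ is the multiplier $e^{-4\pi^2vt^2}$. It is defined for $v\ge0$, and for all real $v$ on observables with bounded spectrum. Estimating the moments of $\check h$, we get for $K\ge1$
\begin{equation}\label{heat}
\frac{\|e^{v\ell_0^2}\Phi\|_m}{C(1+|v|)^c\|\Phi\|_m}\le
\begin{cases}
1,&v\ge0,\\
K^ce^{4\pi^2|v|(K+1)^2},&\text{spectrum in }|t|\le K,\\
K^ce^{-4\pi^2v(K-1)^2},&\text{spectrum in }|t|\ge K,\ v\ge v_0>0 .
\end{cases}
\end{equation}

We now parametrize the potentials. Put
\[
\Xi\psi(\lambda)=\frac\lambda2\psi(\lambda)-\int\psi[\lambda,x]\rho_0(x)dx .
\]
The operator $T$ sends the $j$th Chebyshev polynomial of the first kind in $\lambda/2$ to the $(j-1)$th one of the second kind, and $\Xi$ sends it back. By approximation, $\Xi Tf=f-\omega(f)$ and $T\Xi\psi=\psi$ for smooth functions.

Let $P$ be smooth and positive on $\mathbb R$, equal to $1$ for large $|\lambda|$, with $\int P\rho_0=1$. Define $V$ by $V'=2\Xi P$. Then $V'(\lambda)/2-\mathrm{p.v.}\int P\rho_0(x)(\lambda-x)^{-1}dx$ vanishes on $[-2,2]$ and has the sign of $\lambda$ outside. Hence the equilibrium density is $\rho=P\rho_0$. Also
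\begin{equation}\label{master}
\tfrac12V'\psi(\lambda)-\int\psi[\lambda,x]\mu(dx)=\Xi(P\psi)(\lambda).
\end{equation}
Any potential satisfying \textbf{C1--C4} agrees near $[-2,2]$ with one of this form. By (\ref{conf}), it suffices to prove (\ref{main}) for the latter.

A \emph{state} is the law $\pi$ of the points (\ref{xi}) for the potential
\[
V+n^{-1}\big(u-(\kappa-1)\log P\big),
\]
where $V'=2\Xi P$ and $u\in C_b^\infty$ (smooth, and bounded with all derivatives). To a state we attach $\Lambda$ and $y$ of (\ref{Lam}), now with
\begin{equation}\label{thetau}
\theta=\frac12\rho_0(\lambda_0)Tu(\lambda_0)-\frac{\kappa-1}{2\pi}\arcsin\frac{\lambda_0}2,
\end{equation}
and we put
\[
v=\frac\kappa{4\pi^2}\log\Lambda,\qquad\Omega=v\ell_0^2-\theta\ell_0 .
\]
The model (\ref{model}) corresponds to $u=(\kappa-1)\log P$. The Gaussian state, $P=1$ and $u=0$, is denoted by $\pi_{a,b}$, where $b=n\int_{-2}^{\lambda_0}\rho_0$ and $a=n-b$. Thus $a$ and $b$ are real and $a+b$ is an integer.

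\begin{lemma}\label{l:1}
If $(a',b')$ is $(a,b-1)$ or $(a-1,b)$, then
\[
\pi_{a',b'}\simeq\pi_{a,b}\big(1+\Omega_{a',b'}-\Omega_{a,b}+O(n^{-2})\big).
\]
\end{lemma}

\textbf{Proof.} By reflection it suffices to treat $(a,b-1)$. Put $\bar n=n-\kappa/2$ and $\varepsilon=1/\bar n$. By \cite{DE} there is a tridiagonal $n\times n$ matrix $J$ with independent entries and $J_{11}\sim N(0,\kappa\varepsilon)$, whose eigenvalues $x_i$ have density proportional to $\prod|x_i-x_j|^\beta\prod e^{-x_i^2/2\kappa\varepsilon}$. The squared first components $w_i$ of the unit eigenvectors are independent of the $x_i$, and have the Dirichlet law with all parameters $1/\kappa$. Deleting the first row and column gives the same model with $n-1$ points and the same $\varepsilon$.

Let $\E_\sigma$ refer to the eigenvalues and weights of $J-\sigma e_1e_1^T$, $\sigma\ge0$. As $\sigma\to\infty$, the lowest eigenvalue tends to $-\infty$ and the others tend to those of the minor. We write $r=\rho_0(\lambda_0)$, use for the moment the coordinates $\xi_i=\bar nr(x_i-\lambda_0)$, and put $U^i_\sigma\{\varphi\}=\bar n\E_\sigma\{w_i\varphi\}$. Since $\partial_\sigma x_i=-w_i$,
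\begin{equation}\label{fl1}
\frac d{d\sigma}\E_\sigma\{\Phi\}=-r\sum_iU_\sigma^i\{\partial_i\Phi\}.
\end{equation}

The density of $\E_\sigma$ with respect to $\E_0$ is $\exp\{-\bar n(\sigma\bar x+\sigma^2/2)/\kappa\}$, where $\bar x=\sum w_ix_i$. Integration by parts on the simplex along the field $\sum_jw_j(\delta_{ij}-w_i)\partial_{w_j}$ gives
\[
\E_\sigma\big\{w_i\big(n+\bar n\sigma(x_i-\bar x)\big)\,\big|\,x\big\}=1 .
\]
The same density shows that $-\E_\sigma\{\bar xF\}=(\sigma+\kappa\varepsilon\partial_\sigma)\E_\sigma\{F\}$ for a fixed function $F(x,w)$. We combine these two identities and use $n=\bar n+\kappa/2$. For a function $\varphi$ of $x$ and $\sigma$ this yields
\begin{equation}\label{fl2}
U^i_\sigma\{Q\varphi\}=\E_\sigma\{\varphi\}-\kappa\varepsilon\frac d{d\sigma}\big(\sigma U_\sigma^i\{\varphi\}\big),
\end{equation}
where
\[
Q=q(\sigma,x_i)-\kappa\varepsilon(\sigma\partial_\sigma+\tfrac12),\qquad q(\sigma,x)=1+\sigma x+\sigma^2 .
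\]

Thus the weights can be eliminated from (\ref{fl1}) by inverting $Q$. Write $Q=q_0-\varepsilon Q_1$, with $q_0=q(\sigma,\lambda_0)\ge c(1+\sigma)^2$ and $Q_1=\kappa(\sigma\partial_\sigma+\frac12)-\sigma\xi_i/r$. Formally,
\[
Q^{-1}=\sum_{p\ge0}\varepsilon^p(q_0^{-1}Q_1)^pq_0^{-1}=\sum_{j\ge0}\xi_i^jR_j,
\]
where the $R_j=O(\varepsilon^j)$ act on $\sigma$ only. Consider the equation
\begin{equation}\label{Z}
\partial_\sigma Z=r\sum_j\ell_jR_jZ,\qquad Z(\infty)=1 .
\end{equation}
Substituting $Z=\tau_{-s(\sigma)}(1+\varepsilon Y_1+\varepsilon^2Y_2+\dots)$ with $s(\sigma)=r\int_\sigma^\infty q_0^{-1}$, we find the $Y_j(\sigma)\in\cU$ by successive integration. By induction, $\partial_\sigma Y_j$ is $O((1+\sigma)^{-2})$, and remains so after any number of the operations $\sigma\partial_\sigma$ and $\partial_{\lambda_0}$.

Truncate $Z$ and $Q^{-1}$ at an order $M\ge2$, and put $\varphi^i=rQ^{-1}\partial_iZ\Phi$. Both $Q\varphi^i-r\partial_iZ\Phi$ and $\partial_\sigma Z\Phi-\sum_i\varphi^i$ are bounded by $Cn^{d-M}(1+\sigma)^{-2}\|\Phi\|_m$. Since $\sum_iU^i_\sigma\{1\}=\bar n$, relations (\ref{fl1}) and (\ref{fl2}) give
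\[
\frac d{d\sigma}\Big(\E_\sigma\{Z\Phi\}-\kappa\varepsilon\sigma\sum_iU^i_\sigma\{\varphi^i\}\Big)=O\big(n^{d+1-M}(1+\sigma)^{-2}\|\Phi\|_m\big).
\]
The second term on the left vanishes at $0$ and at $\infty$, because $\varphi^i=O((1+\sigma)^{-2})$. Hence $\E_\infty\simeq\E_0Z(0)$. Returning to the coordinates (\ref{xi}) by affine maps, we obtain a complete expansion of $\pi_{a,b-1}$ in terms of $\pi_{a,b}$. It remains to compute its first terms.

If we drop $\kappa\varepsilon(\sigma\partial_\sigma+\frac12)$ from $Q$, then (\ref{Z}) is a transport equation, and $Z(0)$ is the composition with the flow $\Theta$ of $\dot x=-\varepsilon/q(\sigma,x)$ over $0\le\sigma<\infty$. Put $A(x)=\int_0^\infty q^{-1}d\sigma$, so that $A(2\cos\phi)=\phi/\sin\phi$. The involution $\sigma\mapsto1/\sigma$ preserves the measures $q^{-1}d\sigma$ and $\partial_xq^{-1}d\sigma$. Therefore the $\varepsilon^2$ coefficient of $\Theta$, which is $\iint_{\sigma'<\sigma}\partial_xq^{-1}(\sigma)q^{-1}(\sigma')$, equals $AA'/2$:
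\begin{equation}\label{Theta}
\Theta(x)=x-\varepsilon A+\tfrac12\varepsilon^2AA'+O(\varepsilon^3).
\end{equation}

Let $\mathcal M_t$ be the distribution function of the semicircle law with mass $t$ and radius $2\sqrt{t\varepsilon}$. The quantity $t-\mathcal M_t(x)$ is conserved by $dx/dt=\sqrt{\varepsilon/t}\,A(x/\sqrt{t\varepsilon})$. The flow of this equation from $t=\bar n+\frac12$ to $t=\bar n-\frac12$ also has the form (\ref{Theta}). Thus
\[
\mathcal M_{\bar n-1/2}\circ\Theta=\mathcal M_{\bar n+1/2}-1+O(n^{-2}).
\]
In the coordinate (\ref{xi}) of the state $(a,b)$ we have
\[
\mathcal M_{\bar n+1/2}=b+\theta_{a,b}+\frac{1-\kappa}4+\xi+\frac{p(\lambda_0,\xi)}n+O(n^{-2}),
\]
with $p$ smooth in $\lambda_0$ and polynomial in $\xi$. The same formula for $(a,b-1)$ gives $\mathcal M_{\bar n-1/2}$. So, from the coordinate of the first state to that of the second, $\Theta$ is the map $\xi\mapsto\xi-(\theta_{a,b-1}-\theta_{a,b})+O(n^{-2})$. This accounts for the $\ell_0$ term of the lemma.

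The dropped part of $Q$ adds to $\partial_\sigma Y_1$ the terms
\[
\kappa r\,q_0^{-1}(\sigma\partial_\sigma+\tfrac12)(q_0^{-1})\,\ell_0+\kappa r^2\sigma q_0^{-3}\ell_0^2 .
\]
The first is a multiple of $\partial_\sigma(\sigma q_0^{-2})$ and integrates to zero. The second contributes $-\kappa r^2I\ell_0^2$ to $Y_1(0)$, where $I=\int\sigma q_0^{-3}=\int\sigma^3q_0^{-3}$. From $\sigma q_0=\sigma+\sigma^3+\lambda_0\sigma^2$ we get $I=-\frac12A'-\frac14\lambda_0A''$. With $\lambda_0=2\cos\phi$ this reads
\[
4\pi^2r^2I=1-\frac{3\cos\phi\,(\phi-\sin\phi\cos\phi)}{2\sin^3\phi}.
\]
Since $\pi a=n(\phi-\sin\phi\cos\phi)$ and $\pi\Lambda=4n\sin^3\phi$, the right side equals $n\,\partial_b\log\Lambda$ at fixed $a$. Hence $-\kappa\varepsilon r^2I=v_{a,b-1}-v_{a,b}+O(n^{-2})$. $\square$

\medskip
Now we vary the potential. A \emph{path} is a family of states $\pi_t$, $0\le t\le1$, in which $P$ and $u$ are affine in $t$, while $n$ and $\int_{-2}^{\lambda_0}\rho$ are constant. A dot denotes $d/dt$.

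\begin{lemma}\label{l:2}
Along a path, $\dot\pi_t\simeq\pi_t\big(\dot v\ell_0^2-\vartheta(t)\ell_0+O(n^{-1})\big)$ with a smooth function $\vartheta$. If $u\equiv0$, or if $P$ does not depend on $t$, then $\vartheta=\dot\theta$.
\end{lemma}

\textbf{Proof.} Write $\nu^r$ for $\nu^{\otimes r}$. We first check that, uniformly in $t$,
\begin{equation}\label{conc}
\E\{|\nu^r(F)|\}\le Cn^{2r/3}\|F\|_{C^{3r}},\qquad F\in C_b^\infty(\mathbb R^r).
\end{equation}
The argument is standard (cf.\ \cite{MM}). Let $\mathcal E$ be the equilibrium energy. Let $U\ge0$ be $V-2\int\log|\cdot-x|\mu(dx)$ minus its value on $[-2,2]$, and put
\[
Y=\int_0^\infty e^{-s/n}|\hat\nu(s)|^2\frac{ds}s+n\sum_iU(\lambda_i).
\]
Using $\log|x|\le\log|x+i/n|$, we get
\[
n\sum_iV(\lambda_i)-\sum_{i\ne j}\log|\lambda_i-\lambda_j|\ge n^2\mathcal E+Y-Cn\log n .
\]
Jensen's inequality for $\mu^{\otimes n}$ bounds the partition function below by $e^{-n^2\mathcal E/\kappa-Cn}$. Hence $\E\{e^{Y/2\kappa}\}\le e^{Cn\log n}$. Split a function $f$ into parts supported in $[-4,4]$ and outside $[-3,3]$, and use the Fourier transform for the first part. This gives $|\nu(f)|\le C(1+Y^{1/2}+Y/n)\|f\|_{C^3}$. Applying this bound in each variable proves (\ref{conc}).

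For $f\in C_b^\infty$ put
\[
\psi=\frac{Tf}P,\qquad L_\psi=\sum_i\psi(\lambda_i)\partial_{\lambda_i},\qquad f^\sharp=\frac{(\kappa-1)(Tf)'-u'Tf}{2P}.
\]
Integration by parts along $L_\psi$, together with (\ref{master}), gives the loop equation
\begin{equation}\label{loop}
\E\{G\nu(f)\}=\frac\kappa{2n}\E\{L_\psi G\}+\frac1{2n}\E\{G\nu^2(\psi[\cdot,\cdot])\}+\E\Big\{G\Big(\mu+\frac\nu n\Big)(f^\sharp)\Big\}.
\end{equation}
Take $G=\Phi\,\nu(f_2)\cdots\nu(f_r)$. We have $n^{-1}L_\psi\nu(f_j)=(\mu+\nu/n)(\psi f_j')$. By Taylor's formula at $\lambda_0$, the operator $L_\psi/2n$ acts on $\Phi$ as a series
\[
z(f)\ell_0+O(n^{-1}),\qquad z(f)=\tfrac12\rho_0(\lambda_0)Tf(\lambda_0).
\]

By linearity and approximation we may replace $f\otimes f_2\otimes\dots\otimes f_r$ with any $F\in C_b^\infty(\mathbb R^r)$. Then (\ref{loop}) expresses $\E\{\Phi\nu^r(F)\}$, up to $O(n^{-M}\|\Phi\|_m)$, as a finite sum of terms $n^{-j}\E\{D\Phi\cdot\nu^{r'}(F')\}$ with $D\in\cU$. In each of them either $r'<r$, or $j\ge1$ and $r'\le r+1$. In both cases the bound given by (\ref{conc}) improves by at least $n^{-1/3}$. After finitely many iterations, only the terms with $r'=0$ are not negligible. So $\E\{\Phi\nu^r(F)\}$ is expanded as $\pi_t$ applied to a series acting on $\Phi$.

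For $r=1$ the leading coefficient of this series is $\mathfrak m(f)+\kappa z(f)\ell_0$, where $\mathfrak m(f)=\mu(f^\sharp)$. For $F=f\otimes f_2$ it is the product of two such expressions plus a constant. The case $\Phi=1$ shows that in covariances all constant terms cancel.

Put $\chi=-T\dot V/2P$. On $[-2,2]$ the function $\dot V$ equals $2\Xi(\rho_0^{-1}\int_{-2}^\lambda\dot\rho)$ up to a constant. Thus $\chi=-\rho^{-1}\int_{-2}^\lambda\dot\rho$ there, and
\[
\chi(\pm2)=0,\qquad\dot\rho+(\chi\rho)'=0,\qquad\dot\lambda_0=\chi(\lambda_0),\qquad\frac d{dt}\log\rho(\lambda_0)=-\chi'(\lambda_0).
\]
Differentiate the density in $t$ and use (\ref{loop}) with $f=\dot V$. With the coordinates (\ref{xi}) frozen, the derivative of $\E\{\Phi\}$ is
\[
\E\{L_\chi\Phi\}+\kappa^{-1}\mathrm{Cov}\big(\Phi,\ \nu^2(\chi[\cdot,\cdot])+\nu(g)\big),
\]
where $g\in C_b^\infty$ and, on $[-2,2]$,
\[
g=(\kappa-1)\frac{\lambda\chi}{4-\lambda^2}-u'\chi-\dot u .
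\]
The motion of the coordinates cancels the first two Taylor terms of $L_\chi$, and the remaining ones are $O(n^{-1})$. Therefore $\dot\pi_t\simeq\pi_t\mathcal K_t$ for a series $\mathcal K_t$ with leading coefficient
\begin{equation}\label{lead}
\kappa\,(z\otimes z)(\chi[\cdot,\cdot])\,\ell_0^2+z(\tilde g)\,\ell_0,\qquad\tilde g(\lambda)=g(\lambda)+2\mathfrak m(\chi[\lambda,\cdot]).
\end{equation}

To evaluate it we use the identities
\[
(T\otimes T)(\chi[\cdot,\cdot])(\lambda,\lambda)=4\chi[\lambda,\lambda,2,-2],\qquad T^2\chi(\lambda)=4\chi[\lambda,2,-2].
\]
It is enough to check them for $\chi=(\zeta-\lambda)^{-1}$, where they follow from $T\chi=2\chi/\sqrt{\zeta^2-4}$. As $\chi(\pm2)=0$, the coefficient of $\ell_0^2$ in (\ref{lead}) equals
\[
-\frac\kappa{4\pi^2}\Big(\chi'(\lambda_0)+\frac{2\lambda_0\chi(\lambda_0)}{4-\lambda_0^2}\Big)=\dot v .
\]

If $P$ does not depend on $t$, then $\chi=0$ and $z(\tilde g)=-z(\dot u)=-\dot\theta$. If $u\equiv0$, then testing on Chebyshev polynomials gives
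\[
\mathfrak m(f)=(\kappa-1)\big(\tfrac14f(2)+\tfrac14f(-2)-\tfrac12\omega(f)\big).
\]
In this case $\tilde g=-\frac{\kappa-1}2T\chi$, and $z(\tilde g)=(\kappa-1)\chi(\lambda_0)\big/\big(2\pi\sqrt{4-\lambda_0^2}\big)=-\dot\theta$. $\square$

\medskip
The next lemma integrates these relations. We consider three kinds of families $\pi_t$:
\begin{itemize}
\item[(a)] $\pi_{t,t}$, with $t$ an integer;
\item[(b)] $\pi_{a,at}$, with $a$ fixed and $t$ moving in steps $1/a$ through a compact subset of $(0,\infty)$;
\item[(c)] a path. If it is not of the two special types in Lemma \ref{l:2}, we use a primitive of $\vartheta$ in place of $\theta$ in $\Omega_t$.
\end{itemize}
The number of points is denoted by $n_t$.

\begin{lemma}\label{l:3}
In each case there is a series $G_t=1+O(n_t^{-1})$ with the following property. If $\Phi_t=e^{\Omega_{t_1}-\Omega_t}\Phi$ is defined for all real $t$ between $t_0$ and $t_1$, then for every $M$
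\begin{equation}\label{cons}
|\pi_{t_1}(G_{t_1}\Phi)-\pi_{t_0}(G_{t_0}\Phi_{t_0})|\le C\sup_tn_t^{-M}\|\Phi_t\|_m .
\end{equation}
\end{lemma}

\textbf{Proof.} In case (c) we solve $\dot G+\mathcal KG-G\dot\Omega=0$. For the $j$th coefficient $G^{(j)}$ this prescribes
\begin{equation}\label{ode}
\dot G^{(j)}+[\dot\Omega,G^{(j)}]
\end{equation}
in terms of the preceding ones. By nilpotency this is a linear differential equation in a finite dimensional space, so it has a smooth solution. Then $\frac d{dt}\pi_t(G_t\Phi_t)=O(n^{-M}\|\Phi_t\|_m)$, which gives (\ref{cons}).

In the other cases, Lemma \ref{l:1} gives $\pi_{t'}\simeq\pi_tB_t$ for neighboring $t'<t$, with $B_t=1+\Omega_{t'}-\Omega_t+O(n^{-2})$. We solve formally
\[
B_tG_{t'}e^{\Omega_t-\Omega_{t'}}=G_t .
\]
In case (b) we expand in powers of $1/a$. The terms of order $j+1$ again prescribe (\ref{ode}), and we solve with $G=1$ at $t=1$. In case (a) we take $G_t=\sum t^{-j}G^{(j)}$ with constant coefficients. The terms of order $j+1$ prescribe
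\[
jG^{(j)}-\frac\kappa{4\pi^2}[\ell_0^2,G^{(j)}],
\]
and by nilpotency this determines $G^{(j)}$ for $j\ge1$. By Taylor's formula for $\Phi_t$, one step changes $\pi_t(G_t\Phi_t)$ by at most $Cn_t^{-M-2}\sup_{t'\le s\le t}\|\Phi_s\|_m$. Summation gives (\ref{cons}). $\square$

\medskip
\textbf{Proof of Theorem \ref{t:1}.} \emph{Step 1: the limiting functional.} Consider the family (a), in which $\Omega_t=v_t\ell_0^2$. If $\Phi$ has spectrum in $[-K,K]$, then $\|e^{-\Omega_t}\Phi\|_m\le Ct^{\kappa(K+2)^2}\|\Phi\|_m$ by (\ref{heat}). By (\ref{cons}), the limit
\[
\cP(\Phi)=\lim_{t\to\infty}\pi_{t,t}(G_te^{-\Omega_t}\Phi)
\]
exists, does not depend on the (high) truncation, and is bounded by $C\|\Phi\|_m$. Moreover, for such $\Phi$ and every $M$,
\begin{equation}\label{low}
\pi_{t,t}(G_t\Phi)=\cP(e^{\Omega_t}\Phi)+O(t^{-M}\|\Phi\|_m).
\end{equation}
If instead the spectrum of $\Phi$ lies outside $(-K,K)$, we use (\ref{cons}) with $t_1=t$ and $t_0=\lceil\sqrt t\rceil$. The first and third bounds in (\ref{heat}) give, for $K$ large enough in terms of $M$ and $d$,
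\begin{equation}\label{high}
\pi_{t,t}(G_t\Phi)=O(t^{-M}\|\Phi\|_m).
\end{equation}

\emph{Step 2: periodicity.} Gaussian states with the same $n$ differ only by an affine change of coordinates. For bounded $\zeta$ this gives
\begin{equation}\label{shift}
\pi_{t-\zeta,t+\zeta}\simeq\pi_{t,t}\,\tau_{-\zeta}\big(1+O(t^{-1})\big),
\end{equation}
with coefficients polynomial in $\zeta$. On the other hand, Lemma \ref{l:1} connects both $\pi_{t,t}$ and $\pi_{t-1,t+1}$ to $\pi_{t-1,t}$, with no translation. Hence $\pi_{t,t}\simeq\pi_{t,t}\tau_{-1}B$ for a series $B=1+O(t^{-1})$.

Apply this relation to $G_te^{-\Omega_t}\Phi$, with $\Phi$ of bounded spectrum, and use (\ref{low}). We find
\[
\cP(\Phi)=\cP\big(e^{\Omega_t}G_t^{-1}\tau_{-1}BG_te^{-\Omega_t}\Phi\big)+o(1).
\]
Conjugation by $e^{\Omega_t}$ is polynomial in $\log t$, so the right side tends to $\cP(\tau_{-1}\Phi)$. Thus $s\mapsto\cP(\tau_s\Phi)$ has period $1$.

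For arbitrary $\Phi$ and $K\ge|k|$ we put
\[
\cS_k(\Phi)=\int_0^1e^{2\pi iks}\,\cP(\tau_s\Pi_K\Phi)\,ds .
\]
By periodicity, this does not depend on $K$, it satisfies $\cS_k\tau_s=e^{-2\pi iks}\cS_k$, and a multiplier $h$ acts under $\cS_k$ as the number $h(k)$. Also $\cP=\sum_k\cS_k$ on observables with bounded spectrum.

We say that a family of states has the \emph{standard form} if there is a series $H=1+O(n^{-1})$ such that, for every $M$ and all large integers $K$,
\begin{equation}\label{std}
\pi(\Phi)=\sum_{|k|\le K}\Lambda^{-\kappa k^2}e^{2\pi iky}\cS_k(H\Phi)+O(n^{-M}\|\Phi\|_m).
\end{equation}
This is equivalent to (\ref{main}). By (\ref{low}) and (\ref{high}), the states $\pi_{t,t}$ have the standard form with $H=G_t^{-1}$. By (\ref{shift}), so do the states $\pi_{t-\zeta,t+\zeta}$, with coefficients polynomial in $\zeta$.

\emph{Step 3: transfer.} We show that the standard form passes from $t_0$ to $t_1$ in the families (b) and (c). Some care is needed, since $v$ may decrease. Put $K_n=A_0\sqrt{\log n}$. We claim that for any state and any $M$, if $A_0$ is large, then
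\begin{equation}\label{ultra}
|\pi(\Psi)|\le Cn^{-M}\|\Psi\|_m\quad\text{for all $\Psi$ with spectrum outside $(-K_n,K_n)$.}
\end{equation}
Indeed, take a small $P_*\in C_c^\infty(-2,2)$ with $P_*(\lambda_0)>0$, such that $P_*\rho_0$ has zero integral on each side of $\lambda_0$. The path $P+(t-1)P_*$, with $u$ fixed, ends at the given state, and $v$ increases strictly along it. So (\ref{cons}) applies to $G_1^{-1}\Psi$. By the last bound in (\ref{heat}), the term at $t=0$ is $O(n^{d+1-cA_0^2}\|\Psi\|_m)$. This proves (\ref{ultra}).

Return to a family (b) or (c). By (\ref{ultra}) we may replace $\Phi$ with $\Phi'=\Pi_{K_n}\Phi$ in $\pi_{t_1}(G_{t_1}\Phi)$. The differences $\Omega_{t_1}-\Omega_t$ have bounded coefficients, so $\|\Phi'_t\|_m\le Cn^{cA_0^2}\|\Phi\|_m$ with $c$ independent of $m$. This is a fixed power of $n$. We may therefore use (\ref{cons}), and then (\ref{std}) at $t_0$, with a larger $M$.

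Under $\cS_k$, the operator $e^\Omega$ acts as $\Lambda^{-\kappa k^2}e^{2\pi ik\theta}$, and $y-\theta$ is constant modulo $1$ along the family. Also $\cS_k(D\Phi')=\cS_k(D\Phi)$ for $D\in\cU$ and large $n$. We obtain (\ref{std}) at $t_1$, with the series
\[
H_{t_1}=e^{\Omega_{t_0}-\Omega_{t_1}}H_{t_0}G_{t_0}e^{\Omega_{t_1}-\Omega_{t_0}}G_{t_1}^{-1}.
\]

\emph{Step 4: conclusion.} Given $(a,b)$, choose a bounded $\zeta$ such that $t=a+\zeta$ is an integer. The family (b) connects $\pi_{t-\zeta,t+\zeta}$ to $\pi_{a,b}$. Hence $\pi_{a,b}$ has the standard form, with coefficients smooth in $\lambda_0$ and polynomial in $\zeta$.

The number $\zeta$ depends irregularly on $n$, but it can be eliminated. The expansion is valid for $\zeta,\zeta+1,\dots,\zeta+p$, for any fixed $p$, with the same $\Lambda$ and $y$. We combine these expansions with the Lagrange weights which evaluate a polynomial of degree at most $p$ at zero. These weights are bounded. So, to any given order, we may put $\zeta=0$. This proves (ii) in the Gaussian case.

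For general $V$ we apply Step 3 to two paths. The first is $1+t(P-1)$ with $u\equiv0$. In the second, $P$ is fixed and $u=t(\kappa-1)\log P$. This proves (ii).

Finally, (ii) gives $\pi_{t,t}(\Phi)\to\cS_0(\Phi)$. It also bounds all moments of the number of points in a fixed interval. Since $\pi_{t,t}$ converges weakly to $\mathrm{Sine}_\beta$ \cite{VV}, the second assertion of (i) follows. $\square$

\section{Proofs of Theorems \ref{t:2} and \ref{t:3}}

\textbf{Proof of Theorem \ref{t:2}.} Let $g$ be smooth with compact support in $\{x_1<\dots<x_l\}$. Then $\int gF_n=\E\{\Phi_g\}$ for a local observable $\Phi_g$. It is the sum of $g$ over increasing $l$-tuples of points in the first case, and the integral of $g$ against the indicator of the event in the second. We have $\|\Phi_g\|_m\le C\|g\|_{C^{m+1}}$ and $\E\{D\Phi_g\}=\int gD^*F_n$. Thus Theorem \ref{t:1} gives the expansion in the sense of distributions, with $F^{(k)}$ defined by $g\mapsto\cS_k(\Phi_g)$.

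We claim that on compact sets
\begin{equation}\label{reg}
\|F_n\|_{C^p}\le C_pn\quad\text{for every }p .
\end{equation}
Let $\psi_1,\dots,\psi_p\in C_c^\infty(\mathbb R)$, and let $h\in C_c^\infty(\mathbb R)$ equal $1$ near their supports. In this proof $L_\psi=\sum\psi(\xi_i)\partial_i$. For $\psi=\psi_j$, integration by parts gives $\E\{L_\psi G\}=\E\{GA_\psi\}$, where
\[
A_\psi=\frac2\kappa\sum_i\psi(\xi_i)f(\xi_i)-\frac1\kappa\sum_{i\ne j}h(\xi_i)h(\xi_j)\psi[\xi_i,\xi_j]-\sum_i\psi'(\xi_i),
\]
\[
f(x)=\mathrm{p.v.}\int\frac{h(\xi)\,n\mu(d\xi)}{x-\xi}-\int\frac{1-h(\xi)}{x-\xi}\,\nu(d\xi).
\]
Here $\mu$ and $\nu$ are written in the coordinate $\xi$, and we used the equilibrium equation to express $V'$.

The fields $L_{\psi_j}$ do not move the points on which $f$ depends. Iterating, we get $\E\{L_{\psi_1}\cdots L_{\psi_p}G\}=\E\{GS\}$. The variable $S$ is a polynomial in single and double sums, over the points in a bounded interval, of fixed smooth functions and derivatives of $f$. Outside the event in (\ref{rig}), both the number of these points and the derivatives of $f$ are $O(n^\delta)$. On that event they are $O(n)$. Taking $\delta$ small, we get $\E\{|S\Phi_g|\}\le Cn\|g\|_\infty$.

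Suppose $g$ is supported in a product of disjoint closed intervals, and $\psi$ equals $1$ near the $i$th of them and $0$ near the others. Then $L_\psi\Phi_g=\Phi_{\partial_ig}$. So all derivatives of $F_n$ are locally measures of mass $O(n)$, and (\ref{reg}) follows from the Sobolev embedding.

We now use interpolation. Suppose that a function $f_n$ satisfies, on compact sets,
\[
\|f_n\|_{C^p}\le C_pn^c\ \text{ for all }p,\qquad\Big|\int gf_n\Big|\le Cn^{-M}\|g\|_{C^m}.
\]
The choice $g=h^2\bar f_n$, with a cutoff $h$, gives $\|hf_n\|^2_{L^2}\le Cn^{c-M}$. Interpolating between $L^2$ and higher Sobolev norms, we conclude that
\begin{equation}\label{interp}
\|hf_n\|_{C^p}\le C_pn^{c-M/4}\quad\text{for all }p .
\end{equation}

Let $\mathcal Q$ be the polynomial in $\ell_0$ which equals $1$ at $-2\pi ik$ and $0$ at $-2\pi ik'$ for the other $|k'|\le K$. For the states $\pi_{t,t}$, formula (\ref{std}) shows that $f_t=\Lambda^{\kappa k^2}(G_t\mathcal Q)^*F_{2t}$ approximates the distribution $F^{(k)}$ with an error $O(t^{-M})$. Here $M$ is as large as we wish if $K$ and the truncation are large. By (\ref{reg}), the differences $f_{t+1}-f_t$ satisfy (\ref{interp}) with $c=\kappa k^2+1$. Hence $f_t$ converges locally in every $C^p$, and $F^{(k)}$ is smooth.

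We can now apply (\ref{interp}), with $c=1$, to the remainder in the expansion of $F_n$. As $M$ is arbitrary, the theorem follows. $\square$

\medskip
For Theorem \ref{t:3} we use the exponential of a smoothed counting function. We work with the Gaussian ensemble at $\lambda_0=0$. For a positive integer $p$, let
\[
f(s)=c_p\int_{-\infty}^s(1+x^2)^{-p}dx,\qquad f(\infty)=1,
\]
and put
\[
f_\eta(\lambda)=f(\lambda/\eta),\qquad e_\eta=e^{-2\pi ik\nu(f_\eta)},\qquad \mathcal F(\eta)=\E\{e_\eta\}.
\]
Let $\cR$ be the span of the functions $(s\pm i)^{-j}$, $j\ge1$, regarded as functions of $\lambda=\eta s$.

\begin{lemma}\label{l:4}
Let $0<\delta<1$ and $n^{\delta-1}\le\eta\le1$. For $g_1,\dots,g_r\in\cR$ and every $M$,
\begin{equation}\label{meso}
\E\{e_\eta\,\nu(g_1)\cdots\nu(g_r)\}=O(1)\,\mathcal F(\eta)+O(n^{-M}).
\end{equation}
Moreover, $|\mathcal F(\eta)|\ge n^{-\kappa k^2-1}$ for large $n$.
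\end{lemma}

\textbf{Proof.} The space $\cR$ is closed under products and under $\eta\partial_\lambda$, and it contains $\eta f_\eta'$. If $g\in\cR$, then $\eta g[\cdot,\cdot]\in\cR\otimes\cR$ and $\mu(g)=O(\eta)$. The formula for $T(\zeta-\lambda)^{-1}$ shows that $Tg\in\cR$, with coefficients bounded uniformly in $\eta$.

Therefore (\ref{loop}) expresses the left side of (\ref{meso}) through expectations of the same type. Each of them has either fewer factors $\nu$ and a bounded coefficient, or at most $r+1$ factors and a coefficient $O(1/n\eta)=O(n^{-\delta})$. By (\ref{rig}), each factor is $O(n^{\delta/2})$ in every moment. Iteration gives (\ref{meso}).

We have $\eta\mathcal F'(\eta)=-2\pi ik\E\{e_\eta\nu(g)\}$ with $g=-sf'(s)\in\cR$. By (\ref{loop}) and (\ref{meso}),
\[
\eta\mathcal F'=\Big(-2\pi^2\kappa k^2\mu(f'_\eta Tg)-2\pi ik\,\mu(g^\sharp)+O(n^{-\delta})\Big)\mathcal F+O(n^{-M}).
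\]
The number $\mu(g^\sharp)$ is real. The number $\mu(f_\eta'Tg)$ is bounded, and as $\eta\to0$ it tends to
\[
\frac1{\pi^2}\,\mathrm{p.v.}\iint\frac{s'f'(s)f'(s')}{s-s'}\,ds\,ds'=-\frac1{2\pi^2},
\]
by symmetrization. So the real part of the coefficient of $\mathcal F$ is bounded, and it tends to $\kappa k^2$ as $\eta\to0$ and $n\to\infty$. By the central limit theorem \cite{Jo}, $\mathcal F(1)$ has a nonzero limit. Integrating the equation from $1$ down to $\eta$, with $M$ large, gives the lower bound. $\square$

\medskip
\textbf{Proof of Theorem \ref{t:3}.} Put $\eta=n^{\delta-1}$ and $L=n\eta/\pi$, so that $s=\xi/L$. Using a smooth cutoff, modify $f$ on $|s|\ge L$ to a function $\tilde f$ which equals $0$ for $s\le-2L$ and $1$ for $s\ge2L$. Then $\tilde f-f$ and its derivatives are $O(L^{1-2p})$. Let $h(x)=e^{-1/(1-x^2)}\mathbf 1_{|x|<1}$. Let $h_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
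\[
\Phi=\exp\Big(-2\pi ik\sum_i\tilde f(\xi_i/L)\Big)\;h_0\Big(L^{-3}\sum_ih(\xi_i/3L^2)\Big).
\]
This observable is local, because $k$ is an integer.

For every $\alpha>0$ the derivatives of $h$ are $O(h^{1-\alpha})$. By H\"older's inequality, on the support of $\Phi$ their sums over a configuration of $n'$ points are $O(n'^\alpha L^3)$. The number of points with $|\xi_i|\le2L^2$ is $O(L^3)$ there. Hence $\Phi\in\cO_1$ and $\|\Phi\|_m\le CL^{c(m)}$, where $c(m)$ does not depend on $\delta$ or $p$.

Suppose that $\cS_k$ vanishes on the local elements of $\cO_1$. Take $M=\kappa k^2+3$ in (\ref{main}) and put
\[
\mathcal Q=\prod_{k'\ne k,\ \kappa k'^2<M}(\ell_0+2\pi ik')^J .
\]
We have $\cS_{k'}\circ(\ell_0+2\pi ik')=0$, and commutation with $\ell_0$ is nilpotent. So for large $J$ every term in the expansion of $\E\{\mathcal Q\Phi\}$ vanishes. Choosing $\delta$ small, we get
\begin{equation}\label{upper}
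|\E\{\mathcal Q\Phi\}|\le Cn^{-M}L^c\le Cn^{-\kappa k^2-2}.
\end{equation}

We compute the same expectation directly. By (\ref{rig}) the factor $h_0$ can be omitted with an error $O(n^{-M})$. Choosing $p$ large, we can replace $\tilde f$ by $f$ with the same error. Next, for $j\ge1$,
\[
\ell_0^j\sum_if(\xi_i/L)=\delta_{j,1}+o(1)+L^{-j}\nu(f^{(j)}(s)),
\]
where $o(1)$ is not random and $f^{(j)}\in\cR$. Hence (\ref{meso}) gives
\[
|\E\{\mathcal Q\Phi\}|=\Big(\prod_{k'}|2\pi(k'-k)|^J+o(1)\Big)|\mathcal F(\eta)|+O(n^{-M}).
\]
By Lemma \ref{l:4} this is at least $cn^{-\kappa k^2-1}$, which contradicts (\ref{upper}). $\square$

\end{document}
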